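\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\lb}{\bar\lambda}
\newcommand{\vth}{\vartheta}
\newcommand{\vph}{\varphi}
\newcommand{\Th}{\Theta}
\newcommand{\om}{\omega}
\newcommand{\pt}{\partial_t}
\newcommand{\half}{\tfrac12}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\Cyl}{\mathscr C}
\newcommand{\Emin}{E_{\min}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

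\title{\sc Teichm\"uller harmonic map flow into targets that support bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rupflin and Topping proved that the Teichm\"uller harmonic map flow from a closed hyperbolic surface cannot pinch a collar in finite time if the target contains no harmonic spheres. We extend this to large classes of targets that do contain harmonic spheres. These include all closed surfaces and all closed locally symmetric spaces, for arbitrary initial data, and all real-analytic targets at energies up to twice that of the smallest bubble. We also show that the statement for arbitrary closed targets is false: there are metrics on $T^2\times S^2$, arbitrarily close to the standard one in $C^\infty$, for which the flow degenerates in finite time from surfaces of every genus at least two.
\end{abstract}

\section{Introduction}

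Let $M$ be a closed oriented surface of genus $\gamma\ge2$ and let $N=(N,G)$ be a closed connected Riemannian manifold. The Teichm\"uller harmonic map flow of Rupflin and Topping \cite{RT1} lets a map $u:M\to N$ and a hyperbolic metric $g$ on $M$ descend the energy $E(u,g)=\frac12\int_M|du|_g^2\,dv_g$ together, according to
\begin{equation}\label{flow}
\pt u=\tau_g(u),\qquad \pt g=\frac{\eta^2}{4}Re\big(P_g(\Phi(u,g))\big).
\end{equation}
Here $\eta>0$ is a coupling constant, $\tau_g(u)$ is the tension field, $\Phi$ is the Hopf differential, and $P_g$ is the $L^2$-projection onto holomorphic quadratic differentials. Smooth solutions satisfy
\begin{equation}\label{dissipation}
\frac{dE}{dt}=-\|\tau_g(u)\|_{L^2}^2-\eta^{-2}\|\pt g\|_{L^2}^2 .
\end{equation}

By work of Rupflin \cite{R}, initial data $(u_0,g_0)$ with $u_0\in H^1(M,N)$ determine a unique weak solution with nonincreasing energy on a maximal interval $[0,T)$. It is smooth apart from finitely many times at which \emph{bubbles}, i.e.\ nonconstant harmonic maps $S^2\to N$, split off. If $T<\infty$, then the length of a closed geodesic tends to zero as $t\uparrow T$, and we say that the flow \emph{degenerates in finite time}. If $T=\infty$, then the flow decomposes $u_0$ into branched minimal immersions \cite{RT1,RTZ,HRT}.

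The main theorem of \cite{RT2} says that $T=\infty$ when $N$ supports no bubbles. For other targets, Rupflin and Topping \cite{RT3} showed how to continue the flow on surfaces of lower genus should a degeneration occur. Robertson and Rupflin \cite{RR} proved that degeneration is forced if the image of a collar around a geodesic of length $\ell$ is stretched to length $\ell^{-1/4-\delta}$. They realised this for the flow from a cylinder into a noncompact target, and gave a compact example for a rescaled flow in which the map is harmonic at all times. For the flow \eqref{flow} between closed manifolds there was, to our knowledge, no example of finite-time degeneration, and no target with bubbles for which it had been excluded.

In this paper we provide both. Let $\Emin(N)\in(0,\infty]$ be the infimum of the energies of bubbles in $N$.

\begin{thm}\label{mainthm}
Suppose that one of the following holds.
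\begin{enumerate}
\item[(i)] $N$ has the same universal cover as a Riemannian product of closed manifolds, each of which is a surface, or is locally symmetric, or supports no bubbles.
\item[(ii)] $N$ is real-analytic and $E(u_0,g_0)\le 2\Emin(N)$.
\item[(iii)] $E(u_0,g_0)\le\Emin(N)$.
\end{enumerate}
Then the solution of \eqref{flow} with initial data $(u_0,g_0)$ exists for all $t\in[0,\infty)$.
\end{thm}

Part (i) places no restriction on the initial data. It contains the main theorem of \cite{RT2}, since without bubbles the solution is automatically smooth. It also covers round spheres, projective spaces, Grassmannians, compact Lie groups with bi-invariant metrics, and $S^2$ with an arbitrary metric. One would like to drop the hypotheses altogether, but this is impossible.

\begin{thm}\label{counterthm}
Every $C^\infty$ neighbourhood of the standard product metric on $T^2\times S^2$ contains a metric $G$ with $\Emin=4\pi$ and with the following property. For every $\gamma\ge2$, $\eta>0$ and $\ep>0$ there are smooth initial data of energy less than $4\pi(\gamma-1)+\ep$ for which the solution of \eqref{flow} is smooth on $[0,T)$ and degenerates at a time $T\le1$.
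\end{thm}

\begin{rmk}
Taking $\gamma=2$, we see that the energy bound in (iii) is sharp and that analyticity cannot be omitted in (ii). The product metric itself satisfies (i), so the absence of degeneration is not stable under smooth perturbations of the target. Products with flat tori give examples in every dimension at least four, while by (i) there are none in dimension two. We do not settle the case of dimension three, nor that of general analytic targets at energies above $2\Emin$.
\end{rmk}

For Theorem \ref{mainthm} we first show that any bubbles inside a pinching collar must sit at its centre. We then follow a weighted energy in which these bubbles are counted with weight one, and from which their limiting energy is subtracted. Away from the centre, the weight is essentially that of \cite{RT2}, and we use the cancellation between weight and metric found there. Degeneration is impossible unless the bubbles hold much more spare energy than the length of the collapsing geodesic, and this is excluded by a weak {\L}ojasiewicz inequality for the angular energy on cylinders. Related inequalities are due to Topping \cite{T1} and Waldron \cite{W} for the round $S^2$, and to Rupflin, Waldron and Woodward \cite{RWW} for isolated bubbles in analytic targets. We prove the versions we need directly, and for symmetric spaces and surfaces they hold near arbitrary bubble trees.

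In Theorem \ref{counterthm}, a bubble at the centre of a collar slides along an infinite spiral and drags the collar with it. Winding bubbles in warped products go back to Topping \cite{T2}, and their use to stretch a collar is from \cite{RR}. We make the spiral totally geodesic, so that the position of the bubble is governed by a scalar equation. In place of the criterion of \cite{RR}, we use a balance of forces for this equation over very short time intervals.

In Section \ref{sect_ruling} we reduce Theorem \ref{mainthm} to Proposition \ref{quantprop} and Lemma \ref{Wlemma}. Section \ref{sect_ang} contains the estimates on the angular energy that are used throughout. The proposition is proved in Section \ref{sect_quant}, the lemma in Section \ref{sect_W}, and Theorem \ref{counterthm} in Section \ref{sect_ex}. The appendix records what we need from \cite{RT2} about collars.

\section{Ruling out collar degeneration}\label{sect_ruling}

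We embed $N$ isometrically in a Euclidean space, with second fundamental form $A$. Consider a map $u$ from a cylinder $I\times S^1$ with the flat metric $ds^2+d\theta^2$. We write $\tau_0=\Delta u+A(u)(\nabla u,\nabla u)$ for its tension, $\oint$ for integration over $\{s\}\times S^1$, and $\bar u(s)$ for the mean of $u$ over this circle. We set $\Cyl_r(s)=(s-r,s+r)\times S^1$ and
\[
\begin{gathered}
p=\oint|\nabla u|^2,\qquad \vth=\oint|u_\theta|^2,\qquad \Th=\oint|\nabla(u-\bar u)|^2,\qquad \cT^2=\oint|\tau_0|^2,\\
H=\oint\big(|u_s|^2-|u_\theta|^2\big)=p-2\vth,\qquad K=\oint u_s\cdot u_\theta .
\end{gathered}
\]
Then $\vth\le\Th\le p$, and integration by parts gives
\begin{equation}\label{HK}
H'=2\oint\tau_0\cdot u_s,\qquad K'=\oint\tau_0\cdot u_\theta .
\end{equation}
If $|I|\ge4$, let $I^{\rm end}$ consist of the two subintervals of length $2$ at the ends of $I$. We measure the failure of $u$ to be a harmonic map with constant ends by
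\[
\cD(u)=\Big(\int_{I^{\rm end}}p\,ds\Big)^{1/2}+\int_I\cT\,ds+\|\tau_0\|_{L^2(I\times S^1)}^{3/4}.
\]

\begin{defn}\label{quantdef}
The target $N$ is \emph{$E_0$-quantised} if there are a finite set $\cE\subset\R$ and a constant $C_1$ such that
\begin{equation}\label{Q}
\dist\Big(\int_I\vth\,ds,\ \cE\Big)\le C_1\cD(u)
\end{equation}
for every compact interval $I$ with $|I|\ge4$ and every smooth map $u:I\times S^1\to N$ of energy at most $E_0$.
\end{defn}

Only small values of $\cD(u)$ matter here. We use the angular energy because it agrees with the energy on a bubble, which is conformal, but does not see a geodesic neck.

\begin{prop}\label{quantprop}
The target $N$ is $E_0$-quantised in each of the following cases: $N$ is as in Theorem \ref{mainthm}(i); $N$ is real-analytic and $E_0<2\Emin$; or $E_0<\Emin$.
\end{prop}

For a solution of \eqref{flow} we set
\[
\Gamma(t)=1+\|\tau_g(u)\|_{L^2(M,g)}^2,\qquad \kappa=\frac{\eta^2}{4\pi^2}.
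\]
By \eqref{dissipation}, $\Gamma$ is integrable over finite time intervals.

\begin{lemma}\label{Wlemma}
Let $N$ be $E_0$-quantised, and let $(u,g)$ be a smooth solution of \eqref{flow} with energy at most $E_0$ on an interval ending at $T<\infty$. Suppose that a continuous family of simple closed geodesics has length $2\pi\la(t)\to0$ as $t\uparrow T$, and set $\lb(t)=\max_{[t,T)}\la$. Then there are $t_0<T$, $C<\infty$ and a locally Lipschitz function $W\ge-C\lb$ on $[t_0,T)$ such that, almost everywhere,
\begin{equation}\label{Wineq}
\frac{d}{dt}\Big(\frac W\lb\Big)\le-\frac1{2\kappa}\Big(\frac{\lb'}{\lb}\Big)^2+C\Gamma .
\end{equation}
\end{lemma}

Granting these two statements, the first main theorem follows quickly.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Suppose $T<\infty$. The solution is smooth just before $T$, and by \cite[Proposition 1.3]{RT3} there is a family of simple closed geodesics whose length tends to zero as $t\uparrow T$. The metric is not stationary, so the energy eventually drops strictly below its initial value. Hence Proposition \ref{quantprop} and Lemma \ref{Wlemma} apply near $T$. Integrating \eqref{Wineq} and using $W/\lb\ge-C$, we find that $(\log\lb)'\in L^2(t_0,T)$. Thus $\log\lb$ is bounded, which contradicts $\lb\to0$.
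\end{proof}

\section{Controlling the angular energy}\label{sect_ang}

In this section and the next, constants depend only on $N$ and an upper bound $E_0$ for the energy, unless we say otherwise. Recall the standard estimate (see \cite[Lemma 2.1]{DT} or \cite[Lemma 3.3]{RT2})
\begin{equation}\label{epsreg}
\int_{\Cyl_{1/2}(s)}|\nabla^2u|^2\le C\Big(E(u;\Cyl_1(s))+\|\tau_0\|^2_{L^2(\Cyl_1(s))}\Big),
\end{equation}
valid when $E(u;\Cyl_1(s))<\ep_0$ for a small $\ep_0=\ep_0(N)>0$. For a map on $I\times S^1$, let $\cA_0$ be the set of $s\in I$ with $\dist(s,\partial I)\ge1$ and $E(u;\Cyl_1(s))\ge\ep_0$. We put
\[
\cA=\cA_0\cup\{s\in I:\dist(s,\partial I)\le1\},\qquad d=\dist(\cdot,\cA),\qquad d_0=\dist(\cdot,\cA_0).
\]
The set $\cA$ is covered by at most $E_0/\ep_0+2$ intervals of length $4$.

The following lemma is an integrated form of the familiar exponential decay of angular energy \cite{QT,LW,T1,RT2}.

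\begin{lemma}\label{agmon}
If $\ep_0(N)$ is small enough, then every Lipschitz weight $\nu:I\to(0,\infty)$ with $|\nu'|\le\nu/4$ satisfies
\[
\int_I\nu^2\Th\,ds\le C\int_{\{d\le1\}}\nu^2p\,ds+C\int_I\nu^2\cT^2\,ds .
\]
\end{lemma}

\begin{proof}
Let $v=u-\bar u$ and $\chi=\nu\min\{1,d\}$. On each circle $v$ has mean zero, $\oint|v|^2\le\vth$, and the oscillation of $u$ is at most $C\vth^{1/2}$. Extend $A$ to a Lipschitz family of bilinear forms on the ambient space. Subtracting the constant $A(u(s,0))(\bar u_s,\bar u_s)$, we obtain
\[
\Big|\oint v\cdot A(u)(\nabla u,\nabla u)\Big|\le C\vth p+C(\vth p\,\Th)^{1/2}\le\tfrac1{16}\Th+C\vth p .
\]
Let $s\notin\cA$ and $D=\|\tau_0\|_{L^2(\Cyl_1(s))}$. By \eqref{epsreg} and the trace inequality, $p(s)\le C(\ep_0+\ep_0^{1/2}D)$. Treating the cases $D^2\le\ep_0$ and $D^2>\ep_0$ separately, and using $\vth\le p$ in the second, we get $\vth p\le C\ep_0(\vth+D^2)$. Testing the equation for $\Delta u$ with $\chi^2v$ therefore gives, for small $\ep_0$,
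\[
\int\chi^2\Th\le\Big(\half\int\chi^2\Th+2\int(\chi')^2\vth\Big)+\tfrac14\int\chi^2\Th+C\int\chi^2(\cT^2+D^2).
\]
As $\nu$ varies slowly, the last integral is at most $C\int\nu^2\cT^2$. On $\{d>1\}$ we have $(\chi')^2\le\chi^2/16$, so this part of the second term can be absorbed on the left. On $\{d\le1\}$ we use $|\chi'|\le2\nu$ and $\Th\le p$.
\end{proof}

We now turn to hyperbolic collars, with the notation $\la,\rho,\xi$ of the appendix. Integrals in $s$ with no specified range are over the whole collar. The function
\[
R=(2|K|-H)_+\le2\vth
\]
measures how far the Hopf differential is from that of a curve. It satisfies $H\ge-R$ and
\begin{equation}\label{Rprops}
|H|\le H+2R,\qquad 2|K|\le H+R .
\end{equation}
The next lemma is a variant of \cite[Lemma 2.1]{RR}, whose idea of splitting off logarithmic neighbourhoods of $\cA$ we follow. We need the tension to enter linearly and locally.

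\begin{lemma}\label{collarlemma}
There are $\rho_0>0$ and $C_0<\infty$ such that the following holds for each $\rho_1\in(0,\rho_0]$, with $C$ depending also on $\rho_1$. Let $u$ be a smooth map from a collar, with energy at most $E_0$, and let
\[
\cB=\{s:\ \rho(s)\le\rho_1,\ d(s)\le C_0\log(1/\rho(s))\}.
\]
Then, with $\Gamma=1+\|\tau_g(u)\|_{L^2}^2$,
\begin{align}
\int_{\cB^c}\vth\rho^{-2}\,ds&\le C\Gamma,\label{thetaest}\\
\int R\rho^{-2}\,ds&\le C\Gamma+C\la^{-1}\log(1/\la)\,\|\tau_g(u)\|_{L^2(\cB\times S^1,g)}.\label{Rest}
\end{align}
\end{lemma}

\begin{proof}
Since $1/\rho$ is $1$-Lipschitz, Lemma \ref{agmon} applies with $\nu=\min\{\rho^{-1}+4,e^{d/4}\}$, and gives $\int\nu^2\vth\le C\Gamma$. Outside
\[
\cB_0=\{\rho\le\rho_1/2,\ d\le4\log(1/\rho)\}\subset\cB
\]
we have $\rho^{-1}\le C\nu$. This proves \eqref{thetaest}, and also bounds the part of the integral in \eqref{Rest} that lies outside $\cB_0$.

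Let $s\in\cB_0$ and $\Lambda=\log(1/\rho(s))$. For a suitable constant $C'$, the interval $I_s=[s,s+C'\Lambda]$ contains a subinterval of length $40\Lambda$ that avoids $\cA$. Let $s_0$ be its midpoint. If $\rho_0$ is small and $C_0$ is large, then $\rho$ varies by at most a factor $2$ on $I_s$, and $I_s\subset\cB$. Put $\delta=\|\tau_0\|_{L^2(I_s\times S^1)}$. Lemma \ref{agmon} on the subinterval, with $\nu=e^{-|\cdot-s_0|/4}$, gives
\[
\int_{s_0-1}^{s_0+1}\vth\le C\min\{\rho(s)^{10}+\delta^2,\ 1\}\le C(\rho(s)^5+\delta).
\]
So $R\le C(\rho(s)^5+\delta)$ at some point of $I_s$. By \eqref{HK}, $R$ varies by at most $C\delta$ on $I_s$, and hence
\[
R(s)\le C\rho(s)^5+C\rho(s)\|\tau_g(u)\|_{L^2(\cB\times S^1,g)}.
\]
Multiply by $\rho^{-2}$ and integrate, using $\int\rho^2\le2$, $\rho\ge\la$ and $|\cB_0|\le C\log(1/\la)$.
\end{proof}

\section{Quantisation of the angular energy}\label{sect_quant}

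In this section we prove Proposition \ref{quantprop}. Throughout, $u:I\times S^1\to N$ is as in Definition \ref{quantdef}, and $\ep$ is any small positive number with $\cD(u)\le\ep$. It suffices to prove \eqref{Q} with $C\ep$ on the right. We write $\phi=|u_s|^2-|u_\theta|^2-2i\,u_s\cdot u_\theta$ for the coefficient of the Hopf differential.

\subsection{Cutting out the bubbles}

\begin{lemma}\label{cutting}
There are disjoint intervals $I_j=[s_j^-,s_j^+]\subset I$, $1\le j\le k\le C$, in increasing order and of length at most $C\log(1/\ep)$, such that the following hold.
\begin{enumerate}
\item[(a)] $\big|\int_I\vth-\sum_jE(u;I_j\times S^1)\big|\le C\ep$.
\item[(b)] $\int_{I_j}p^{1/2}\le C$ and $\int_{I_j\times S^1}|\phi|\le C\ep$.
\item[(c)] $\Th(s_j^\pm)\le C\ep^2$ and $p(s_j^\pm)\le C\ep^{4/3}$.
\item[(d)] $p(s_1^-)+p(s_k^+)\le C\ep^2$, and $p(s_{j+1}^-)\le C\big(p(s_j^+)+\ep^2\big)$.
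\end{enumerate}
If $\cA_0$ is empty then $k=0$, and if $\cA_0$ has diameter at most $\log(1/\ep)$ then $k\le1$.
\end{lemma}

\begin{proof}
Near each end of $I$, at distance between $1$ and $3/2$ from it, choose a point at which $p\le2\ep^2$. Let $I'$ be the interval between these two points. Since $\|\tau_0\|_{L^2}\le\ep^{4/3}$, equation \eqref{HK} and Lemma \ref{agmon} with $\nu=\min\{e^{d_0/4},\ep^{-1}\}$ give
\begin{equation}\label{decay}
|H|\le C\ep^{4/3}\ \text{ on }I,\qquad \int_I\min\{e^{d_0/2},\ep^{-2}\}\,\Th\,ds\le C .
\end{equation}
By averaging, there is $r\in[4\log(1/\ep),4\log(1/\ep)+1]$ such that $\Th\le C\ep^2$ at every point with $d_0=r$. Let the $I_j$ be the components of $I'\cap\{d_0\le r\}$. The claims about their number and length are immediate, and (c) follows from $p=H+2\vth$.

The integral of $\vth$ outside the $I_j$ is at most $C\ep^2$. Also $E(u;I_j\times S^1)=\int_{I_j}(\vth+H/2)$ and $|I_j|\ep^{4/3}\le C\ep$. This gives (a). The first part of (b) follows from \eqref{decay} and the Cauchy--Schwarz inequality, because $\int e^{-d_0/2}\le C$.

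For the second part of (b), note that $|\bar\partial\phi|\le C|\tau_0||\nabla u|$. Together with (c), this shows that $\bar\partial(\phi\mathbf 1_{I_j\times S^1})$ is a measure of mass at most $C\ep^{4/3}$. Convolving with the fundamental solution $\frac1{2\pi}\coth\frac{s+i\theta}2$ of $\bar\partial$, we get $\int_{I_j\times S^1}|\phi|\le C(1+|I_j|)\ep^{4/3}$.

Finally, consider a component of $I'\setminus\bigcup I_j$, and let $m$ be the supremum of $H_+$ on it. There $|H'|\le2\cT(m^{1/2}+\vth^{1/2})$. Hence $m\le p(s)+2\ep m^{1/2}+C\ep^2$, where $s$ is either endpoint. So $p=H+2\vth$ is at most $C(p(s)+\ep^2)$ at the other endpoint, which proves (d).
\end{proof}

For homogeneous targets and for surfaces, the bound in (d) also passes through the bubbles.

\begin{lemma}\label{flux}
If $N$ is homogeneous or two-dimensional, then $p(s_j^\pm)\le C\ep^2$ for all $j$.
\end{lemma}

\begin{proof}
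For any vector field $X$ on $N$, with $i$ summed over $s$ and $\theta$,
\begin{equation}\label{firstvar}
\Big[\oint u_s\cdot X(u)\Big]_{s_j^-}^{s_j^+}=\int_{I_j\times S^1}\tau_0\cdot X(u)+\int_{I_j\times S^1}u_i\cdot\nabla_{u_i}X .
\end{equation}
If $X$ is a Killing field, the last integrand vanishes. If $N$ is a surface, then the trace-free part of $u_i\otimes u_i$ has norm at most $C|\phi|$, and so
\begin{equation}\label{tracefree}
u_i\cdot\nabla_{u_i}X=\half|\nabla u|^2(\dv X)(u)+O(|\phi||\nabla X|).
\end{equation}
By (c), there is $\theta_0$ such that on the circle $s=s_j^+$ the functions $u$ and $u_s$ differ from their values at $\theta_0$ by $O(\ep)$, in $L^\infty$ and $L^2$ respectively. Choose $X$ to be Killing or divergence-free, according to the case, with $\|X\|_{C^1}\le C$ and with $X(u(s_j^+,\theta_0))$ a unit vector in the direction of $u_s(s_j^+,\theta_0)$. Then \eqref{firstvar} and (b) give $p(s_j^+)^{1/2}\le C(p(s_j^-)^{1/2}+\ep)$. The lemma follows from (d) by induction.
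\end{proof}

\subsection{Symmetric spaces}

The energies of harmonic spheres in unitary groups are quantised \cite{V}. We obtain a quantitative version by combining the loop of connections associated with a map \cite{U} with a Wess--Zumino integral. For harmonic maps, the link between these objects and the energy appears in work of Hitchin \cite{H}.

\begin{lemma}\label{SUn}
The group $SU(n)$, with the metric $\langle X,Y\rangle=-\operatorname{tr}XY$, is $E_0$-quantised for every $E_0$.
\end{lemma}

\begin{proof}
The periods of the closed bi-invariant $3$-form $\langle\cdot,[\cdot,\cdot]\rangle$ form a discrete group $c\,\mathbb Z$. By (a), it suffices to show that $\pi E(u;I_j\times S^1)$ lies within $C\ep$ of $c\,\mathbb Z$.

Let $\alpha=u^{-1}du$. For $t\in\R/2\pi\mathbb Z$ put $x=\frac12(1-\cos t)$ and $y=\frac12\sin t$, and define
\[
a_s=x\alpha_s-y\alpha_\theta,\qquad a_\theta=x\alpha_\theta+y\alpha_s .
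\]
Since $\alpha$ is flat and $x^2+y^2=x$, we have
\[
\partial_sa_\theta-\partial_\theta a_s+[a_s,a_\theta]=y\,u^{-1}\tau_0 .
\]
Define $\Psi:I_j\times T^2\to SU(n)$ by $\Psi^{-1}\partial_s\Psi=a_s$ and $\Psi(s_j^-,\theta,t)=1$. Then $\beta=\Psi^{-1}d\Psi$ is flat with $\beta_s=a_s$, so
\[
(\partial_s+[a_s,\cdot\,])(a_\theta-\beta_\theta)=y\,u^{-1}\tau_0,\qquad(\partial_s+[a_s,\cdot\,])\beta_t=\pt a_s .
\]
The operator $[a_s,\cdot\,]$ is skew. Integrating in $s$, and using Lemma \ref{flux} and (b), we find that for all $s$ and $t$
\begin{equation}\label{gauge}
\|a_\theta-\beta_\theta\|_{L^2(S^1)}\le C\ep,\qquad|\beta_t|\le CL(\theta),\qquad\|L\|_{L^2(S^1)}\le C,
\end{equation}
where $L(\theta)=\int_{I_j}|\nabla u|\,ds$. In particular $\|\beta_\theta\|_{L^2(S^1)}\le C\ep$ at $s=s_j^+$.

Consider $\Omega=\int_{I_j\times T^2}\langle\beta_s,[\beta_\theta,\beta_t]\rangle$. By flatness, the integrand equals each of
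\[
\langle\beta_\theta,\partial_s\beta_t-\pt\beta_s\rangle,\qquad
\langle\beta_s,\pt\beta_\theta-\partial_\theta\beta_t\rangle,\qquad
\langle\beta_t,\partial_\theta\beta_s-\partial_s\beta_\theta\rangle .
\]
Adding the first two and subtracting the third, we see that it also equals
\[
\partial_s\langle\beta_\theta,\beta_t\rangle-\partial_\theta\langle\beta_s,\beta_t\rangle+\pt\langle\beta_s,\beta_\theta\rangle-2\langle\beta_\theta,\pt a_s\rangle .
\]
A direct computation gives $\int_0^{2\pi}\langle a_\theta,\pt a_s\rangle\,dt=\frac\pi4|\nabla u|^2$. So \eqref{gauge} and (b) yield
\[
\Omega=-\pi E(u;I_j\times S^1)+O(\ep).
\]

Now choose $\theta_0$ with $L(\theta_0)\le C$. Extend $\Psi$ over an extra unit interval in $s$ by the geodesic homotopy from $\Psi(s_j^+,\theta,t)$ to $\Psi(s_j^+,\theta_0,t)$. On the extension, the $s$-derivative is $O(\ep)$, the $\theta$-derivative is $O(\ep)$ in $L^2(S^1)$, and the $t$-derivative is bounded in $L^2(S^1)$. Thus $\Omega$ changes by $O(\ep^2)$. The extended map is independent of $\theta$ on both boundary tori, so it extends further over two solid tori which contribute nothing to the integral. The result is a map from a closed $3$-manifold, and hence $\Omega$ is within $C\ep^2$ of a period.
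\end{proof}

\subsection{Surfaces}

For surfaces we use a constancy argument in the spirit of Allard \cite{A}.

\begin{lemma}\label{surfaces}
Every closed Riemannian surface $N$ is $E_0$-quantised for every $E_0$.
\end{lemma}

\begin{proof}
Let $n(y)$ be the number of preimages of $y\in N$ in $I_j\times S^1$, and let $\bar n$ be its mean. The energy density differs from the absolute value of the Jacobian by at most $|\phi|/2$. So the area formula and (b) give
\[
E(u;I_j\times S^1)=\bar n\operatorname{Area}(N)+O(\ep).
\]
By (a), it remains to show that $\bar n$ is within $C\ep$ of an integer.

Combining \eqref{firstvar}, \eqref{tracefree}, (b) and Lemma \ref{flux}, we find a tensor-valued measure $\mu_1$ and a vector-valued measure $\mu_0$ on $N$, both of mass at most $C\ep$, such that for all vector fields $X$
\[
\int_Nn\dv X=\int_N\nabla X\cdot d\mu_1+\int_NX\cdot d\mu_0 .
\]
Taking $X=\nabla\Delta^{-1}f$ with $f$ of mean zero shows that $n-\bar n=S_1\mu_1+S_0\mu_0$, where $S_1$ and $S_0$ are fixed pseudodifferential operators of order at most zero. For $0<r\le1$, the operators $e^{r\Delta}S_i$ are smoothing and are bounded in the class of operators of order zero. By Calder\'on--Zygmund theory they map measures to $L^{1,\infty}$ with a bound independent of $r$. Letting $r\downarrow0$ gives $\|n-\bar n\|_{L^{1,\infty}}\le C\ep$. Hence $|n(y)-\bar n|\le C\ep$ on a set of positive measure, and $n$ is integer-valued.
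\end{proof}

\subsection{Targets with at most one bubble}

If $N$ is analytic and $\om:S^2\to N$ is harmonic, then the {\L}ojasiewicz--Simon inequality \cite{S}, in the form of \cite[Theorem 5]{FM}, implies that
\begin{equation}\label{simon}
|E(v)-E(\om)|\le C\|\tau(v)\|_{L^2(S^2)}
\end{equation}
for all $v$ sufficiently close to $\om$ in $W^{2,2}$. We need a conformally invariant version.

\begin{lemma}\label{L1loj}
For such $N$ and $\om$ there are $r>0$ and $C<\infty$ with the following property. If $u\in H^1\cap C^0(S^2,N)$ satisfies $\|u-\om\|_{C^0}<r$, and its tension is a measure of mass $m<r$, then $|E(u)-E(\om)|\le Cm$.
\end{lemma}

\begin{proof}
Let $\Pi_y$ be the projection onto $T_yN$, and let $k$ be large. We solve $\tau(v)=k\Pi_v(v-u)$ for $v$ near $\om$ in $W^{2,4}$ by the implicit function theorem. This is possible for small $r$ because the linearisation at $u=v=\om$ is $\Delta-k$ plus lower order terms that are independent of $k$. We may assume that $|\nabla v|\le\|\nabla\om\|_\infty+1$. The difference $w=u-v$ is uniformly small, and $\Pi_vw=w+O(|w|^2)$, so
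\[
\Delta w-kw=\tau(u)+F,\qquad|F|\le C\big(k|w|^2+|\nabla w|^2+|\nabla w|+|w|\big),
\]
with $C$ independent of $k$. Testing with $w$ gives $\int|\nabla w|^2+k|w|^2\le Cm$. The heat kernel bounds on $S^2$ imply
\[
k\|w\|_{L^1}+k^{1/2}\|\nabla w\|_{L^1}\le C(m+\|F\|_{L^1})\le C(m+\|w\|_{W^{1,1}}).
\]
For large $k$, now fixed, we deduce that $\|w\|_{L^2}\le C\|w\|_{W^{1,1}}\le Cm$. Hence $\|\tau(v)\|_{L^2}\le Cm$. Moreover $E(u)-E(v)=\int\nabla v\cdot\nabla w+\frac12\int|\nabla w|^2=O(m)$. Now apply \eqref{simon}.
\end{proof}

\begin{lemma}\label{onebubble}
The target $N$ is $E_0$-quantised if $E_0<\Emin$, or if $N$ is analytic and $E_0<2\Emin$.
\end{lemma}

\begin{proof}
Consider a sequence $u_n$ with $\cD(u_n)\le\ep_n\to0$ and $0\in\cA_0(u_n)$. By standard bubbling analysis \cite{DT}, a subsequence converges on compact sets to a harmonic map, away from finitely many points at which bubbles develop. If the limiting cylinder has a finite end, then the limit is constant near that end, and hence constant by unique continuation. Otherwise the limit extends to $S^2$. The energy on $\Cyl_1(0)$ does not tend to zero, so in either case we obtain a bubble. If $E_0<\Emin$, it follows that $\cA_0$ is empty for small $\ep$, and Lemma \ref{cutting}(a) gives \eqref{Q} with $\cE=\{0\}$.

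In the analytic case, the bubbles of energy at most $E_0<2\Emin$ form a compact set modulo M\"obius transformations. By Lemma \ref{L1loj} they have only finitely many energies. Let $\cE$ consist of these and $0$. If \eqref{Q} fails, then we have a sequence as above for which $\dist(\int\vth,\cE)/\ep_n\to\infty$. There is only enough energy for one bubble $\om$. So the sets $\cA_0(u_n)$ are uniformly bounded, $k=1$, and $p(s_1^\pm)\le C\ep_n^2$ by (d).

Cap off $I_1\times S^1$ with two discs. On each, extend $u_n$ by the nearest point projection to $N$ of the Euclidean harmonic extension of its boundary values. Such an extension has oscillation $O(\ep_n)$, normal derivative $O(\ep_n)$ in $L^2(S^1)$, and energy and $L^1$ tension $O(\ep_n^2)$. We obtain maps $\tilde u_n:S^2\to N$ whose tension has mass $O(\ep_n)$, and by (a) their energy is $\int\vth+O(\ep_n)$.

By \eqref{decay} and \eqref{epsreg}, the oscillation of $u_n$ over each of the sets $\{s\in I_1:\pm s\ge\Lambda\}\times S^1$ is at most $Ce^{-\Lambda/4}+o(1)$. On compact sets, either $u_n\to\om$ uniformly, or the limit is constant and $\om$ develops at a point with no neck \cite{QT,LW}. In both cases $\tilde u_n\to\om$ uniformly after composition with M\"obius transformations. Lemma \ref{L1loj} now gives $\int\vth=E(\om)+O(\ep_n)$, a contradiction.
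\end{proof}

\begin{proof}[Proof of Proposition \ref{quantprop}]
It remains to treat the targets of Theorem \ref{mainthm}(i). The property of being $E_0$-quantised for all $E_0$ is clearly preserved by rescaling and by Riemannian products, and it passes from $N'$ to $N$ if there is a totally geodesic isometric immersion $N\to N'$. It depends only on the universal cover: if $\cD(u)$ is small, then $u$ maps some circle to a short loop, and so $u$ lifts.

In view of Lemmata \ref{surfaces} and \ref{onebubble}, we need only consider the de Rham factors of a symmetric space. Euclidean factors, and by \cite{B} also those of noncompact type, cover closed manifolds of nonpositive curvature, and these support no bubbles \cite[Lemma 2.1]{RT2}. An irreducible factor of compact type is mapped to the identity component of its isometry group by the Cartan map $q\mapsto\sigma_q\sigma_o$, where $\sigma_q$ is the symmetry at $q$. Composing with a faithful representation gives a totally geodesic immersion into some $SU(n)$, which is homothetic by irreducibility. So Lemma \ref{SUn} applies.
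\end{proof}

\section{Controlling the weighted energy}\label{sect_W}

In this section we prove Lemma \ref{Wlemma}, working on the collar around the collapsing geodesic. With $C_1$ as in \eqref{Q}, fix $\ep\in(0,\frac12)$ such that
\begin{equation}\label{epschoice}
\ep^2+C_1\kappa\ep+8C_1^2\kappa\ep\le\tfrac14 .
\end{equation}
Constants $C$ may now depend on $\ep$ and on the flow, but not on $t$, and we increase $t_0<T$ as necessary. We write $\tau=\tau_g(u)$ and $e=\frac12|du|_g^2$.

\subsection{Bubbles lie at the centre of the collar}

Let $\psi$ be a smooth nonincreasing function, equal to $1$ on $[0,\frac14]$ and to $0$ on $[1,\infty)$. For $0<r\le\frac1{10}$ set $\psi_r=\psi(\xi^2/r^2)$ and $E_r(t)=\int\psi_re\,dv_g$. Then $E_r$ is nondecreasing in $r$.

Suppose $r\ge\ep\lb(t)/16$. Then $\rho\le Cr$ on the support of $\psi_r$, so $|\nabla\psi_r|+|\pt\psi_r|\le C$ by \eqref{geometry} and \eqref{errors}. From \eqref{identity} and \eqref{Rprops} we get
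\[
|E_r'|\le C\Gamma+C|b|\int(H+2R)\rho^{-2}\,ds .
\]
By \eqref{bformula}, \eqref{Rest} and \eqref{bbounds}, the last term is at most
\[
C\Big(\frac{|b|^2}{\la^3}+|b|\Gamma+\frac{|b|}{\la}\log(1/\la)\|\tau\|_{L^2}\Big)\le C\big(\Gamma+\|\pt g\|_{L^2}^2\big).
\]
This bound is integrable in time and independent of $r$. Since $\lb$ is nonincreasing, the limits $E_r(T)=\lim_{t\uparrow T}E_r(t)$ exist, and $E_r(t)-E_r(T)\to0$ uniformly over $r\ge\ep\lb(t)/16$. Setting $E_*=\lim_{r\downarrow0}E_r(T)$, we conclude that
\begin{equation}\label{Estar}
E_{r(t)}(t)\to E_*\qquad\text{whenever}\qquad\ep\lb(t)/16\le r(t)\to0 .
\end{equation}

Fix a small $r_0\le\rho_0$ with $E_{4r_0}(T)<E_*+\ep_0/2$. For $t$ near $T$, the region $\{\ep\lb/16\le|\xi|\le2r_0\}$ then carries energy less than $\ep_0$. Take $\rho_1=r_0/2$ in Lemma \ref{collarlemma}. Over an $s$-interval of length $C\log(1/\rho)$, the function $\xi$ changes by only $O(\rho^2\log(1/\rho))$. Hence, for $t\ge t_0$,
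\begin{equation}\label{centre}
\cB\subset\{|\xi|\le\ep\lb/4\}.
\end{equation}

\subsection{Evolution of the weighted energy}

Let $\mu(t)=\ep\lb(t)e^{-10(t-t_0)/\ep^2}$, with $t_0$ so close to $T$ that $\ep\lb/2\le\mu\le\ep\lb$. We define
\[
\vph_1=\min\Big\{1,\frac{\la^2+\mu^2}{\rho^2}\Big\},\qquad\vph=\psi_{r_0}\vph_1,
\]
\[
W=\int\vph e\,dv_g-E_*,\qquad Q=\int\vph|\tau|^2\,dv_g .
\]
Thus $\vph=1$ on $\{|\xi|\le\mu\}$, which contains $\cB$, and $\vph_1\le2\lb^2\rho^{-2}$ everywhere. For each fixed $r$ we have $\psi_\mu\le\vph\le\psi_r+8\lb^2r^{-2}$, so \eqref{Estar} shows that $W(t)\to0$ as $t\uparrow T$.

\begin{lemma}\label{Wderiv}
For almost every $t\in[t_0,T)$,
\[
W'\le-\frac Q2-\frac{2(\la')^2}{\kappa\la}+C\lb\,\Gamma .
\]
\end{lemma}

\begin{proof}
We apply \eqref{identity}. On $\{|\xi|>\mu\}$, by \eqref{geometry} and \eqref{errors},
\[
|\nabla\vph_1|\le2\vph_1,\qquad\pt\vph_1=-b_1\frac{1-\vph_1}{\rho^2}+\frac{(\mu^2)'}{\rho^2}+O(\lb^2).
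\]
The exponentially small term in \eqref{identity}, and the terms in which $\psi_{r_0}$ is differentiated, are $O(\lb^2\Gamma)$. The term containing $\nabla\vph_1$ is at most $\frac12Q+4\int_{\{|\xi|>\mu\}}\vph e\,dv_g$. The last integral is cancelled by the term containing $(\mu^2)'$, because on this region
\[
\frac{(\mu^2)'}{\rho^2}\le-\frac{20}{\ep^2}\,\frac{\mu^2}{\la^2+\mu^2}\,\vph_1\le-4\vph_1 .
\]
Integration of $e\,dv_g$ over $\theta$ gives $(H/2+\vth)\,ds$. Hence
\[
W'\le-\frac Q2-\int\psi_{r_0}\big(\half b_1H-b_2K\big)\rho^{-2}\,ds-\int\psi_{r_0}(1-\vph_1)(b_1\vth+b_2K)\rho^{-2}\,ds+C\lb^2\Gamma .
\]
Removing $\psi_{r_0}$ from the first integral costs $O(|b|)=O(\la)$. So by \eqref{bformula} that integral equals $|b|^2/(2\kappa\la^3)+O(\la)$.

The second integral is over $\{|\xi|>\mu\}\subset\cB^c$. By \eqref{thetaest}, the term with $\vth$ is $O(\la\Gamma)$. Since $|K|\le(p\vth)^{1/2}$, the term with $K$ is at most
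\[
C|b_2|\mu^{-1}\Gamma^{1/2}\le\frac{b_2^2}{2\kappa\la^3}+C\lb\,\Gamma .
\]
What remains of $|b|^2/(2\kappa\la^3)$ is $b_1^2/(2\kappa\la^3)$, and $b_1=-2\la\la'$.
\end{proof}

Integrating from $t$ to $T$, where $W$ tends to zero, we obtain the lower bound $W(t)\ge-C\lb(t)$ claimed in Lemma \ref{Wlemma}.

\subsection{An upper bound for the weighted energy}

The following lemma is the only place where quantisation is used.

\begin{lemma}\label{Wupper}
At times $t\in[t_0,T)$ with $\la=\lb$ and $J:=-\la'/\la\ge0$, we have
\[
\frac W\la\le(1+\ep^2+C_1\kappa\ep)\frac J\kappa+4C_1\Big(\frac{\ep Q}\la\Big)^{1/2}+C(1+\la\Gamma).
\]
\end{lemma}

\begin{proof}
Put $Y=\la^2\Gamma+\la\log(1/\la)Q^{1/2}$. Since $b_1=2\la^2J$, it follows from \eqref{Rest}, \eqref{centre}, \eqref{Rprops} and \eqref{bformula} that
\begin{equation}\label{absH}
\la^2\int R\rho^{-2}\,ds\le CY,\qquad\la^2\int|H|\rho^{-2}\,ds\le\frac{2\la J}\kappa+CY .
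\end{equation}
By this and \eqref{thetaest}, the region $\{\mu\le|\xi|\le2\mu\}$ has energy at most $C(\la J+Y)$. Each of its two components has $s$-length at least $\ep/(10\la)$. So there is an interval $I$ with $\{|\xi|\le\mu\}\subset I\subset\{|\xi|\le2\mu\}$ and
\[
\Big(\int_{I^{\rm end}}p\Big)^{1/2}\le C\big(\la(\la J+Y)\big)^{1/2}\le\ep\la J+C(\la+Y).
\]
On $I$ we have $\vph\ge\frac12$ and $\rho^2\le2\la^2$, and $\int_I\rho^2\,ds\le4\ep\la$. Therefore
\[
\int_I\cT\le3(\ep\la Q)^{1/2},\qquad\|\tau_0\|^{3/4}_{L^2(I\times S^1)}\le(4\la^2Q)^{3/8}\le2\la^{1/8}\big(\la+(\la Q)^{1/2}\big).
\]

We claim that
\begin{equation}\label{angupper}
\int_I\vth-E_*\le C_1\cD(u|_{I\times S^1})+CY .
\end{equation}
Choose $c>0$ so that $\cE$ does not meet $(E_*,E_*+2c)$. If $\int_I\vth\le E_*+c$, then $\int_I\vth-E_*\le\dist(\int_I\vth,\cE)$, and \eqref{angupper} follows from \eqref{Q}. Otherwise we use \eqref{Estar} and \eqref{absH}, which give, for $t$ near $T$,
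\[
\int_I\vth=E(u;I\times S^1)-\half\int_IH\le E_*+\frac c2+CY .
\]
Since now $\int_I\vth-E_*>c$, this implies $\int_I\vth-E_*\le2CY$, proving the claim.

Finally, $\vph\le(1+\ep^2)\la^2\rho^{-2}$. So \eqref{absH} and \eqref{thetaest} yield
\[
W=\half\int\vph H+\int\vph\vth-E_*\le(1+\ep^2)\frac{\la J}\kappa+CY+\Big(\int_I\vth-E_*\Big).
\]
We insert \eqref{angupper} and the bounds for the three terms of $\cD$. As $Y\le\la^2\Gamma+o(1)(\la Q)^{1/2}$ when $t\uparrow T$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Wlemma}]
The function $\lb$ is locally Lipschitz. At almost every time, either $\lb'=0$, or $\lb=\la$ and $\lb'=\la'<0$. In the first case \eqref{Wineq} is immediate from Lemma \ref{Wderiv}. In the second, Lemma \ref{Wderiv} gives
\[
\Big(\frac W\lb\Big)'=\frac{W'}\la+J\frac W\la\le-\frac Q{2\la}-\frac{2J^2}\kappa+J\frac W\la+C\Gamma .
\]
We insert Lemma \ref{Wupper}, and use
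\[
4C_1J(\ep Q/\la)^{1/2}\le\frac Q{2\la}+8C_1^2\ep J^2
\]
together with the bound $\la J\le C$ from \eqref{bbounds}. By \eqref{epschoice} the result is at most $-\frac3{4\kappa}J^2+CJ+C\Gamma$, which implies \eqref{Wineq}.
\end{proof}

\section{A flow that degenerates in finite time}\label{sect_ex}

We now prove Theorem \ref{counterthm}. It suffices to treat $\gamma=2$. Indeed, a surface of genus $\gamma$ covers one of genus two with degree $\gamma-1$. Pull-back by a finite covering commutes with $P_g$, because its adjoint, the sum over sheets, also preserves holomorphic quadratic differentials. So solutions pull back to solutions, and degeneration persists.

\subsection{The target}

Let $h(z)=\exp(-z^{1/6})$ for $z>0$.

\begin{lemma}\label{target}
Every $C^\infty$ neighbourhood of the product metric on $T^2\times S^2$ contains a metric $G$ with $\Emin=4\pi$ that admits a totally geodesic isometric immersion of
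\begin{equation}\label{warped}
\big(\R\times S^2,\ dz^2+(1+V_0(z))g_{S^2}\big),
\end{equation}
where $V_0\ge0$ is smooth and $V_0(z)=\int_z^\infty h$ for all $z$ beyond some $z_*>1$.
\end{lemma}

\begin{proof}
For small $\alpha>0$, equip $T^2=(\R/2\pi\mathbb Z)^2$ with
\[
G_T=dx^2+\frac{dy^2}{1-\alpha^2\sin^4x}.
\]
On the strip $(0,\pi)\times\R$ in the universal cover, define
\[
B(x,y)=y-\alpha\int_0^x\sin^2\xi\,d\xi,\qquad\beta(x,y)=B(x,y)-\alpha^{-1}\cot x .
\]
Then $|\nabla B|=1$ and $\nabla B\cdot\nabla\beta=0$. So $\{\beta=0\}$ is a gradient line of $B$, and hence a complete geodesic $\sigma_0(z)$, which we parametrise by $z=B$.

Cut off $\int_z^\infty h$ on $[z_*-1,z_*]$ to obtain a function $V_0\ge0$ that vanishes for $z\le z_*-1$. Let $\chi\ge0$ be a smooth function, supported in $(-1,1)$ and equal to $1$ near $0$. Define
\[
V(x,y)=\sum_{j\in\mathbb Z}\big(\chi(\beta)V_0(B)\big)(x,y+2\pi j)\qquad\text{for }0<x<\pi,
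\]
and $V=0$ on the rest of $T^2$. At most one term is nonzero at each point. On the support of that term, $|B-\alpha^{-1}\cot x|\le1$ and $B\ge z_*-1$, so $x$ is small and $B$ is comparable to $1/x$. The derivatives of $\beta$ grow like powers of $1/x$, whereas all derivatives of $V_0$ decay faster than any power. Hence $V$ is smooth, and $V\to0$ in $C^\infty$ as $z_*\to\infty$ with $\alpha$ fixed.

Set $G=G_T+(1+V)g_{S^2}$. Near $\sigma_0$ we have $V=V_0(B)$, so $\nabla V$ is tangent to the geodesic $\sigma_0$. This is precisely the condition for $(z,w)\mapsto(\sigma_0(z),w)$ to be totally geodesic, and the induced metric is \eqref{warped}.

It remains to compute $\Emin$. Bubbles of the product metric have energy in $4\pi\mathbb N$. So along any sequence of metrics converging smoothly to the product, bubbles of energy at most $5\pi$ subconverge, modulo M\"obius transformations, to a single bubble of energy $4\pi$. Thus, if $G$ is close enough to the product, the $S^2$ component of any such bubble has degree $\pm1$. Since $V\ge0$, its energy is at least $4\pi$. Equality is attained on a fibre over a zero of $V$.
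\end{proof}

We fix this target. From now on, $c>0$ and $C$ depend only on it and on $\eta$.

\subsection{Symmetric solutions}

Let $(M,g_0)$ be the double of a one-holed hyperbolic torus across its geodesic boundary $\sigma$, of length $2\pi\la(0)$. The reflection $\iota_1$ across $\sigma$ and the doubled elliptic involution $\iota_2$ are commuting isometries with no common fixed point. On the collar around $\sigma$ they act by $s\mapsto-s$ and $\theta\mapsto\theta+\pi$ respectively.

We choose an initial map $(z,w)$ into \eqref{warped}. We let $z$ be a constant $z_0>z_*$. On the collar we let
\[
w=(\sin\omega(s)\cos\theta,\ \sin\omega(s)\sin\theta,\ \cos\omega(s)),
\]
where $\omega(-s)=\pi-\omega(s)$, $\cos\omega=\tanh s$ on a long interval, and $\omega=0$ for large $s$. We extend $w$ by constants to the rest of $M$. Then
\begin{equation}\label{symm}
z\circ\iota_i=z,\qquad w\circ\iota_1=(w_1,w_2,-w_3),\qquad w\circ\iota_2=(-w_1,-w_2,w_3).
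\end{equation}
The parameters are chosen in the following order. First we take $\ep_1>0$ small, depending on the target, on $\eta$ and on the $\ep$ of the theorem. Then we choose $z_0$ and $\omega$ so that the energy is less than $4\pi+\ep_1\le5\pi$. Finally we take $\la(0)$ very small, which does not affect the energy.

Let $(u,g)$ be the resulting solution on its maximal interval $[0,T)$. By uniqueness it retains the symmetries of the initial data. It is smooth: if a bubble formed at a point, then another would form at a different point of its orbit, and this would require energy $8\pi$. The curve $\sigma$ remains a geodesic, of length $2\pi\la(t)$ say, and $\iota_1,\iota_2$ act on its collar as before.

Solving the map equation in \eqref{warped} for the given metrics $g(t)$, and using uniqueness again, we see that $u(t)$ factors through the immersion of Lemma \ref{target}. So we write $u=(z,w)$. This pair satisfies \eqref{symm}, and
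\begin{equation}\label{zeq}
\pt z=\Delta_gz+h(z)e(w),\qquad z\ge z_0,
\end{equation}
where $e(w)=\frac12|dw|_g^2$ is computed with the round metric, and the lower bound comes from the maximum principle. Since $w$ has degree $\pm1$, its energy is at least $4\pi$. Therefore
\begin{equation}\label{small}
\int_M|dz|^2\,dv_g\le2\ep_1,\qquad\int_0^T\|\tau_g(u)\|_{L^2}^2\,dt\le\ep_1 .
\end{equation}
The area form does not depend on time and $h$ is decreasing. So \eqref{zeq} also gives, for every $\zeta\ge z_0$,
\begin{equation}\label{mass}
\int_M(z(t)-\zeta)_+\,dv_g\le5\pi t\,h(\zeta).
\end{equation}

\begin{lemma}\label{basic}
Let $f=\log(1/\la)$. There is $C_2$ such that, whenever $\la$ is sufficiently small,
\begin{gather}
f'\ge c\la\int_{\{|s|\ge C_2f\}}p\rho^{-2}\,ds-C\big(\Gamma+f\|\tau_g(u)\|_{L^2}\big),\label{fprime}\\
\int_{\Cyl_1(0)}h(z)e(w)\,dv_g\ge\tfrac1{20}\,h(\bar z(0)+1).\label{force}
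\end{gather}
Here $\bar z(s)$ is the mean of $z$ over $\{s\}\times S^1$.
\end{lemma}

\begin{proof}
By \eqref{symm}, $w$ maps the circle $s=0$ to the equator, with odd degree. Given a large $\Lambda$, some circle $s=s_1\in(0,\Lambda)$ is mapped into a disc of area at most $C/\Lambda$. Outside this disc, the local degree of $w$ on $[0,s_1]\times S^1$ is constant on each hemisphere, and it jumps by an odd number across the equator. So one hemisphere is covered, apart from the disc. By reflection, the energy in $\{|s|\le\Lambda\}$ is at least $4\pi-C/\Lambda$.

Fix $\Lambda$ so that $C/\Lambda<\ep_0/2$, and take $\ep_1<\ep_0/2$. Then $\cA_0\subset\{|s|\le\Lambda+1\}$, and the set $\cB$ of Lemma \ref{collarlemma}, with $\rho_1=\rho_0$, lies in $\{|s|<C_2f\}$. By \eqref{bformula} and \eqref{errors},
\[
f'=\frac{\kappa\la}2\int H\rho^{-2}\,ds+O(\la).
\]
Using $H=p-2\vth$ for $|s|\ge C_2f$ and $H\ge-R$ elsewhere, we obtain \eqref{fprime} from Lemma \ref{collarlemma}.

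For $0\le s\le\frac1{10}$ we have $\oint w_3^2\le s\int_M|dw|^2\le\pi$, because $w_3$ vanishes at $s=0$. The pair $(w_1,w_2)$ has mean zero on each circle, so $\oint|w_\theta|^2\ge\oint(w_1^2+w_2^2)\ge\pi$. By \eqref{small}, on at least half of these circles we have $z\le\bar z(0)+1$ everywhere. This gives \eqref{force}.
\end{proof}

\subsection{Collapse of the collar}

The idea is as follows. By \eqref{mass}, the bubble cannot travel far enough for the force $h(z)$ acting on it to fall to order $\la$. This force must be balanced by a steep gradient in the collar, and by \eqref{fprime} such a gradient shrinks $\sigma$ very quickly.

\begin{lemma}\label{halving}
Suppose $T>1$. Let $t_0$ be a time with $\la_0:=\la(t_0)\le\la(0)$, and put $f_0=\log(1/\la_0)$ and $\delta=f_0^{-2}$. If $t_0+\delta\le1$, then $\la$ takes the value $\la_0/2$ in $[t_0,t_0+\delta]$.
\end{lemma}

\begin{proof}
Suppose instead that $\la>\la_0/2$ on this interval, so that $f\le2f_0$. By \eqref{small}, the integral over the interval of the error term in \eqref{fprime} is at most $C(\delta+\ep_1+\ep_1^{1/2})$, which is less than $\log2$. Hence $\la<2\la_0$ throughout. Put $L=2C_2f_0$ and
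\[
P(t)=\la_0^{-1}\int_{\{|s|\ge L,\ |\xi|\le2\la_0\}}p\,ds .
\]
Integrating \eqref{fprime} gives
\begin{equation}\label{Pbound}
\int_{t_0}^{t_0+\delta}P\,dt\le C .
\end{equation}
The region $\{|\xi|\le2\la_0\}$ has $s$-length at most $C/\la_0$. Using \eqref{small} for $|s|\le L$, we find that on this region
\begin{equation}\label{osc}
|\bar z(s)-\bar z(0)|\le C\big(f_0^{1/2}+P^{1/2}\big).
\end{equation}

\emph{The force is large.} Let $\zeta=(f_0-4\log f_0)^6$, so that $h(\zeta)=\la_0f_0^4$. As $\la(0)$ is very small, $\zeta\ge z_0$. The region $\{|\xi|\le\la_0\}$ has area $4\pi\la_0$, so by \eqref{mass} the mean of $z$ over it is at most $\zeta+2f_0^4$. At times when $P\le f_0^4$, it follows from \eqref{osc} that $\bar z(0)+1\le\zeta+3f_0^4$. On $[\zeta,\infty)$ we have $|(\log h)'|\le Cf_0^{-5}$, and so $h(\zeta+3f_0^4)\ge h(\zeta)/2$. By \eqref{force}, we conclude that
\begin{equation}\label{bigforce}
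\int_{\Cyl_1(0)}h(z)e(w)\,dv_g\ge c\la_0(f_0^4-P).
\end{equation}
This also holds, trivially, at times when $P>f_0^4$.

\emph{The force cannot be balanced.} Let $\chi=\chi_0(\xi^2/\la_0^2)$, where $\chi_0$ is a fixed smooth function chosen so that $\chi=1$ for $|\xi|\le\la_0/2$, $\chi=0$ for $|\xi|\ge2\la_0$, and $\int\chi\,d\xi=0$. Put $Z(t)=\int\chi z\,dv_g$. Since $dv_g=d\xi\,d\theta$, estimate \eqref{osc} gives
\begin{equation}\label{Zbound}
|Z|\le C\la_0\big(f_0^{1/2}+P^{1/2}\big).
\end{equation}
On the other hand, by \eqref{zeq},
\[
Z'=\int\chi h(z)e(w)\,dv_g-\int\nabla\chi\cdot\nabla z\,dv_g+\int z\,\pt\chi\,dv_g .
\]
The region where $\chi\ne1$ lies in $\{|s|\ge L\}$, and $h\le1$. So by \eqref{bigforce} the first term is at least $c\la_0f_0^4-C\la_0P$. We have $|\nabla\chi|\le C$, and the support of $\chi$ has area $O(\la_0)$, so the second term is $O(\la_0P^{1/2})$. By \eqref{errors}, $|\pt\chi|\le C\la_0^{-2}e^{-c/\la_0}$, while $\int_Mz\,dv_g\le Cf_0^6$ by \eqref{mass}. So the third term is $O(\la_0)$. Altogether,
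\[
Z'\ge\la_0\big(cf_0^4-C-CP\big).
\]
By \eqref{Pbound}, there are times $t_1$ in the first third of the interval, and $t_2$ in the last third, at which $P\le C/\delta=Cf_0^2$. Integrating from $t_1$ to $t_2$, and using \eqref{Pbound} and \eqref{Zbound}, we get
\[
\frac c3f_0^2-C\le\frac{Z(t_2)-Z(t_1)}{\la_0}\le Cf_0 .
\]
This is false for large $f_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counterthm}]
Take $\la(0)$ so small that also $\sum_{k\ge0}(f(0)+k\log2)^{-2}<1$. If $T>1$, then repeated application of Lemma \ref{halving} gives times $t_k<1$ with $\la(t_k)=2^{-k}\la(0)$ for every $k$. This is impossible for a smooth family of metrics on $[0,1]$. Hence $T\le1$, and the flow degenerates at time $T$.
\end{proof}

\appendix
\section{Appendix}

By the collar lemma (see \cite[Lemma A.1]{RT2}), a simple closed geodesic of length $2\pi\la<2\operatorname{arsinh}(1)$ has a neighbourhood $(-X,X)\times S^1$, with $X<\pi/(2\la)$, on which
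\[
g=\rho^2(ds^2+d\theta^2),\qquad\rho=\frac\la{\cos(\la s)} .
\]
We have $\rho<1$ everywhere, $\rho>1/\pi$ at the ends, and $\rho\le\operatorname{inj}_g\le\pi\rho$. We often use the area coordinate $\xi=\la\tan(\la s)$, for which
\begin{equation}\label{geometry}
\rho^2=\la^2+\xi^2,\qquad d\xi=\rho^2\,ds,\qquad dv_g=d\xi\,d\theta,\qquad|\nabla\xi|_g=\rho,\qquad\Big|\frac d{ds}\frac1\rho\Big|\le1 .
\end{equation}
The two tensions are related by $\tau_0=\rho^2\tau_g(u)$, so $\int\rho^{-2}\cT^2\,ds=\|\tau_g(u)\|_{L^2}^2$.

Under the flow \eqref{flow}, the velocity of the metric on a collar splits $L^2$-orthogonally as
\[
\pt g=Re\big(b\,(ds+i\,d\theta)^2\big)+Re(\om^\perp),\qquad b=b_1+ib_2 .
\]
The following estimates are Proposition 4.10, Remark 4.12, Lemma 5.2 and Remark 5.3 of \cite{RT2}, rewritten in our notation. They hold for every target, with constants depending only on $\gamma$, $\eta$ and an upper bound for the energy:
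\begin{gather}
b_1=\kappa\la^3\int H\rho^{-2}\,ds+O(\la^3),\qquad b_2=-2\kappa\la^3\int K\rho^{-2}\,ds+O(\la^3),\label{bformula}\\
(\la^2)'=-b_1,\qquad|\om^\perp|_g\le C\rho^{-2}e^{-1/\rho},\qquad|\pt(\xi^2)|\le Ce^{-1/\rho}.\label{errors}
\end{gather}
In the last estimate, $\xi^2=\rho^2-\la^2$ is regarded as a function on $M$, and is differentiated at a fixed point. From \eqref{bformula}, and from orthogonality together with $\|(ds+i\,d\theta)^2\|_{L^2}^2\ge c\la^{-3}$, we get
\begin{equation}\label{bbounds}
|b|\le C\la,\qquad|b|^2\le C\la^3\|\pt g\|_{L^2}^2 .
\end{equation}

Finally, let $\vph\ge0$ be a Lipschitz function of $\xi^2$ and $t$, compactly supported in the collar. As $\pt g$ is trace-free, $dv_g$ does not depend on time. Differentiating and integrating by parts, we obtain, with $e=\frac12|du|_g^2$ and $\tau=\tau_g(u)$,
\begin{equation}\label{identity}
\begin{aligned}
\frac d{dt}\int\vph e\,dv_g={}&-\int\vph|\tau|^2\,dv_g-\int\tau\cdot du(\nabla\vph)\,dv_g-\int\vph\big(\half b_1H-b_2K\big)\rho^{-2}\,ds\\
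&+\int\big(\pt\vph+O(\vph\rho^{-2}e^{-1/\rho})\big)\,e\,dv_g .
\end{aligned}
\end{equation}

\end{document}
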